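\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\mass}{\mathsf m}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}

\title{\bf The random-cluster model on nonamenable groups:\\ The triangle condition and mean-field bounds for all $q\geq 1$}
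\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $q\geq 1$ and a unimodular, transitive, nonamenable graph, for instance any Cayley graph of a nonamenable group. We show that the free random-cluster model with cluster weight $q$ satisfies the triangle condition at its critical point, and that the cluster $K$ of a given vertex obeys
\[
\phi_{p_c}(|K|\geq n)\leq n^{-1/2+o(1)}.
\]
The exponent $1/2$ is attained on trees. Two near-critical estimates follow:
\begin{enumerate}
\item The susceptibility and gap exponents satisfy the mean-field bounds $\gamma\leq 1$ and $\Delta\leq 2$.
\item As $p\uparrow p_c$, the $\ell^2$ operator norm of the two-point function is at most $(p_c-p)^{-o(1)}$.
\end{enumerate}
The case $q=1$ was recently settled by OpenAI. For general $q$, the best earlier tail bound had a small exponent depending on the graph. Our argument does not use the BK inequality.
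\end{abstract}

\section{Introduction}\label{sec:intro}

Let $q\geq1$ and $p\in(0,1)$. The \textbf{random-cluster measure} on a finite graph gives each set $\omega$ of open edges a probability proportional to $(p/(1-p))^{|\omega|}q^{k(\omega)}$, where $k(\omega)$ counts the connected components, or \textbf{clusters}, of $\omega$. The choice $q=1$ is Bernoulli percolation, and integer values $q\geq 2$ represent the Ising and Potts models. On an infinite, connected, locally finite simple graph $G=(V,E)$, the measures on an exhaustion by finite induced subgraphs converge weakly to the \textbf{free} random-cluster measure $\phi_p$; see \cite{Grimmett}. We write $K_x$ for the cluster of $x$ and $|K_x|$ for its number of vertices. We fix a vertex $o$, put $K=K_o$, and define the \textbf{critical point} and the \textbf{two-point matrix} by
\[
p_c=\inf\{p:\phi_p(|K|=\infty)>0\}\qquad\text{and}\qquad T_p(x,y)=\phi_p(x\lra y).
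\]

On sufficiently large graphs, critical clusters ought to be no bigger than those of a critical branching process. The standard criterion for mean-field behaviour is the \textbf{triangle condition}
\[
T_{p_c}^3(o,o)=\sum_{x,y\in V}T_{p_c}(o,x)T_{p_c}(x,y)T_{p_c}(y,o)<\infty
\]
of Aizenman and Newman \cite{AN}. For Bernoulli percolation it determines the main critical exponents \cite{AN,BA}, and Hara and Slade \cite{HS} verified it on $\Z^d$ for large $d$.

We are concerned with graphs that are \textbf{nonamenable}, meaning that the edge boundary of every finite vertex set $A$ has size at least $c|A|$ for some fixed $c>0$. We also take $G$ to be transitive and \textbf{unimodular}. The latter means that the mass-transport principle $\sum_yF(o,y)=\sum_xF(x,o)$ holds for every $F:V^2\to[0,\infty]$ that is invariant under the diagonal action of the automorphism group. All Cayley graphs are unimodular \cite[Chapter 8]{LP}.

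For $q=1$, the triangle condition on nonamenable transitive graphs was first proven under a series of additional hypotheses: strong enough expansion \cite{Schonmann}, nonunimodularity \cite{HutNonuni}, Gromov hyperbolicity \cite{HutHyp}, and acylindrical hyperbolicity \cite{ChoiSeo}, among others. A recent preprint of OpenAI \cite{OpenAI} removes all of these. It shows that $T_p$ is a bounded operator on $\ell^2(V)$ for some $p>p_c$.

Much less is known when $q>1$. For $q=2$ one has the special correlation inequalities of the Ising model, and mean-field results have been obtained on highly nonamenable graphs \cite{Schonmann} and on products of trees \cite{HutTrees}. For general $q$, H\"aggstr\"om, Jonasson, and Lyons \cite{HJL} proved that on a unimodular transitive nonamenable graph
\begin{equation}\label{eq:finite}
\phi_{p_c}(|K|=\infty)=0.
\end{equation}
Hutchcroft \cite{HutIsing} improved this to $\phi_{p_c}(|K|\geq n)\leq Cn^{-c}$, where $c$ is a small positive constant depending on $G$ and $q$. There are two obstacles to going further. First, the proof in \cite{OpenAI} relies on the independence of the edges, in particular through the BK inequality. Second, its conclusion is false for large $q$: there are nonamenable Cayley graphs on which $T_p$ is unbounded for every $p>p_c$ (Section~\ref{subsec:example}).

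We show that the triangle condition nevertheless holds for every $q\geq 1$, together with its analogues for all other polygons.

\begin{thm}\label{thm:triangle}
Let $G$ be a connected, locally finite, unimodular, transitive, nonamenable graph, and let $q\geq1$. Then $T_{p_c}^k(o,o)<\infty$ for every $k\geq1$.
\end{thm}

Without the BK inequality, the classical route from the triangle condition to critical exponents is closed. We obtain the mean-field bound on the volume exponent directly.

\begin{thm}\label{thm:tail}
Under the hypotheses of Theorem~\ref{thm:triangle}, for each $\eps>0$ there is a constant $C$ such that
\[
\phi_{p_c}(|K|\geq n)\leq Cn^{-1/2+\eps}\qquad\text{for every $n\geq1$.}
\]
\end{thm}

The exponent $1/2$ is optimal for every $q$, because the free measure on a regular tree is Bernoulli percolation with parameter $p/(p+q(1-p))$. No matching lower bound holds at this level of generality, as the example of Section~\ref{subsec:example} shows.

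\subsection{Near-critical estimates}

Hutchcroft \cite{HutExp} proved the following for the random-cluster model with $q\geq1$ on any infinite transitive graph. If $\phi_{p_c}(|K|\geq n)\leq Cn^{-1/\delta}$ for some $\delta>1$ and all $n$, then there is a constant $C'$ such that
\begin{equation}\label{eq:OSSS}
\phi_p\bigl[|K|^k\bigr]\leq k!\left(\frac{C'}{p_c-p}\right)^{k\delta-1}\qquad\text{for all $p<p_c$ and $k\geq1$.}
\end{equation}
This lets us pass to subcritical parameters. We write $\|\cdot\|$ for the operator norm on $\ell^2(V)$.

\begin{corollary}\label{cor:near}
Under the hypotheses of Theorem~\ref{thm:triangle}, for each $\eps>0$ there is a constant $C$ such that
\[
\phi_p\bigl[|K|^k\bigr]\leq k!\left(\frac{C}{p_c-p}\right)^{(2+\eps)k-1}\qquad\text{and}\qquad \|T_p\|\leq C(p_c-p)^{-\eps}
\]
for all $p<p_c$ and $k\geq1$.
\end{corollary}

In the usual notation, Theorem~\ref{thm:tail} and Corollary~\ref{cor:near} say that $\delta\leq2$, $\gamma\leq1$, and $\Delta\leq 2$. For integer $q\geq2$, the matrix $T_p$ is a constant multiple of the spin correlation matrix of the free $q$-state Potts measure, so the bounds on $T_p$ apply to that measure too.

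\paragraph{Outline of the proof and of the paper.}
We study random long thin clusters, which we call \emph{cables}. A cable of length $\ell$ has a \emph{cost}: its law is at most $e^{a\ell}$ times the law of a true cluster. It also has a \emph{dispersion}: the transition matrix from one end to the other has norm about $e^{-b\ell}$. Nonamenability supplies a cable with $a/b<\infty$, and no cable can have $a<0$.

Suppose that the clusters of size at most $N$ are more plentiful than our theorems allow. We join independent copies of them by cables of length of order $(\log N)/b$, which is long enough to keep them apart. The result is a new cable. Its dispersion is that of the old cables it contains, while each inserted cluster lowers its cost by a power of $N$. The ratio $a/b$ therefore drops by a fixed amount, and finitely many repetitions make it negative.

The delicate point is that the same large cluster can be assembled in many ways. For Theorem~\ref{thm:tail} we control this multiplicity by counting bridges, which are bounded in turn by the fluctuations of an exploration martingale. For Theorem~\ref{thm:triangle} we use instead that the connections which contribute to the operator norm do not pass through anything resembling a cable.

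Both theorems are proven in Section~\ref{sec:main} and the corollary in Section~\ref{sec:cor}. Section~\ref{sec:closing} contains the example mentioned above and some questions.

\begin{remark}
Two ideas in this scheme come from \cite{OpenAI}. One is to use the failure of a mean-field bound to produce connections that disperse in $\ell^2$ much faster than their probability decays. The other is to use pivotal stretches with small operator norm to separate the norm of the two-point matrix from its row sums. The construction in \cite{OpenAI} exchanges pieces between independent Bernoulli configurations. Ours only ever joins disjoint clusters along single edges, which is why it applies to every $q\geq1$.
\end{remark}

\section{Proofs of the main theorems}\label{sec:main}

Fix $G$ and $q$ as in Theorem~\ref{thm:triangle}, let $d$ be the degree of $G$, and write $\phi=\phi_{p_c}$. Comparison with Bernoulli percolation gives $0<p_c<1$. All constants may depend on $G$ and $q$.

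A \textbf{kernel} is a diagonally invariant function $F:V^2\to[0,\infty]$, and its \textbf{mass} is $\mass(F)=\sum_yF(o,y)$. By the mass-transport principle the column sums of $F$ also equal $\mass(F)$. Hence, writing $F^*$ for the transpose and using Schur's test,
\begin{equation}\label{eq:kernels}
\mass(F^*)=\mass(F),\qquad \mass(FF')=\mass(F)\mass(F'),\qquad F(x,y)\leq\|F\|\leq\mass(F).
\end{equation}
Both $\mass$ and $\|\cdot\|$ are subadditive, and both are monotone in the entries. Inequalities between kernels are always meant entrywise.

A \textbf{link} is a triple $L=(H,x,y)$, where $H$ is a finite connected subgraph of $G$ and $x,y$ are vertices of $H$, called the start and the end. They may coincide. Unions, intersections, and sizes of links and subgraphs refer to their vertex sets. A \textbf{bridge} of $L$ is an edge whose removal separates $x$ from $y$ in $H$, and $\Br(L)$ is the number of bridges.

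Let $e_1,\dots,e_n$ be the bridges of $L$ in order from $x$ to $y$. For $0\leq i<j\leq n+1$, let $L[i,j]$ be the part of $L$ strictly between $e_i$ and $e_j$. It is a link that starts at the far endpoint of $e_i$, or at $x$ if $i=0$, and ends at the near endpoint of $e_j$, or at $y$ if $j=n+1$. Its bridges are $e_{i+1},\dots,e_{j-1}$, and it has at least $j-i$ vertices.

For $N\geq1$ we define
\[
S_N(x,y)=\phi(x\lra y,\,|K_x|\leq N),\qquad \chi_N=\mass(S_N),\qquad
\Br_N=\phi\Bigl[\one(|K|\leq N)\sum_{y\in K}\Br(K,o,y)\Bigr].
\]
The theorems follow from three propositions. The first is an upper bound on the number of bridges, proven in Section~\ref{subsec:bridges}.

\begin{prop}\label{prop:few}
Suppose that $0\leq\alpha<1/2$ and that $\phi(|K|\geq n)=O(n^{-\alpha})$. Then $\Br_N=O(N^{3/2-\alpha})$.
\end{prop}

The other two are proven with cables in Sections~\ref{subsec:cables}--\ref{subsec:iterate}.

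\begin{prop}\label{prop:many}
We have $\chi_N^2\leq N^{o(1)}(\chi_N+\Br_N)$ as $N\to\infty$.
\end{prop}

\begin{prop}\label{prop:norm}
We have $\|S_N\|\leq N^{o(1)}$ as $N\to\infty$.
\end{prop}

The proof of Proposition~\ref{prop:norm} will use Theorem~\ref{thm:tail}, which depends only on the first two propositions.

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Let $\alpha_*$ be the supremum of those $\alpha\geq0$ for which $\phi(|K|\geq n)=O(n^{-\alpha})$, and suppose that $\alpha_*<1/2$. Choose $\eta>0$ with $\alpha_*+3\eta<1/2$. There are infinitely many $n$ with $\phi(n\leq|K|<2n)\geq n^{-\alpha_*-\eta}$. Otherwise, \eqref{eq:finite} and a sum over dyadic scales would contradict the definition of $\alpha_*$. Thus $\chi_N\geq(N/2)^{1-\alpha_*-\eta}$ for infinitely many $N$.

Proposition~\ref{prop:few} with $\alpha=\max\{0,\alpha_*-\eta\}$ gives $\Br_N=O(N^{3/2-\alpha_*+\eta})$, and $\chi_N\leq N$ satisfies the same bound. Proposition~\ref{prop:many} now yields $2(1-\alpha_*-\eta)\leq3/2-\alpha_*+\eta$. This says that $\alpha_*+3\eta\geq1/2$, a contradiction.
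\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
Let $F_0=S_1$ and $F_j=S_{2^j}-S_{2^{j-1}}$ for $j\geq1$. Each $F_j$ is positive semidefinite, since $\langle f,F_jf\rangle$ is the expected sum of $(\sum_{x\in H}f(x))^2$ over the clusters $H$ with $2^{j-1}<|H|\leq2^j$. For bounded invariant operators $U$ and $U'$, the mass-transport principle gives $UU'(o,o)=U'U(o,o)$; the sums converge absolutely by Cauchy--Schwarz. Consequently
\[
F_jU(o,o)=F_j^{1/2}UF_j^{1/2}(o,o)\leq\|U\|F_j(o,o).
\]
By \eqref{eq:finite} we have $T_{p_c}=\sum_jF_j$. Expand the $k$th power and group the terms by the largest index $j$ that appears. This gives
\[
T_{p_c}^k(o,o)\leq\sum_{j\geq0}\sum_{i=0}^{k-1}S_{2^j}^{\,i}F_jS_{2^j}^{\,k-1-i}(o,o)\leq k\sum_{j\geq0}\|S_{2^j}\|^{k-1}\phi(|K|>2^{j-1}).
\]
The last series converges by Theorem~\ref{thm:tail} and Proposition~\ref{prop:norm}.
\end{proof}

\subsection{Cluster weights}\label{subsec:weights}

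For a finite connected subgraph $H$, let $\mu(H)$ be the $\phi$-probability that $H$ is a cluster, with exactly its edges open. For a link $L=(H,x,y)$ we put $\mu(L)=\mu(H)$. Let $\kappa=p_c/(q(1-p_c))$. We use the FKG inequality, the domain Markov property, and the monotonicity of free measures in $p$ and in the graph, all of which can be found in \cite[Chapters 3 and 4]{Grimmett}.

\begin{lemma}\label{lem:weights}
Let $H_1,\dots,H_m$ be disjoint finite connected subgraphs of $G$.
\begin{enumerate}
\item If a connected subgraph $H$ is obtained from them by adding $m-1$ edges of $G$, then
\begin{equation}\label{eq:glue}
\mu(H)=\kappa^{m-1}\phi(H_1,\dots,H_m\text{ are clusters})\geq\kappa^{m-1}\prod_{i=1}^m\mu(H_i).
\end{equation}
\item There is a constant $C=C(G,q)$ such that, for $N\geq2/p_c$ and $x,y\notin\bigcup_iH_i$,
\begin{equation}\label{eq:dominate}
\phi\bigl(x\lra y,\,|K_x|\leq N\mid H_1,\dots,H_m\text{ are clusters}\bigr)\leq C\,T_{p_c-1/N}(x,y).
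\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e(H)$ be the number of edges of $H$. Closing all the edges of a cluster $H$ creates $|H|-1$ new clusters. On a finite graph we therefore have
\begin{equation}\label{eq:formula}
\phi_p(H_1,\dots,H_m\text{ are clusters})=\phi_p\Bigl(\text{all edges touching }\bigcup_iH_i\text{ are closed}\Bigr)\prod_{i=1}^m\Bigl(\frac p{1-p}\Bigr)^{e(H_i)}q^{1-|H_i|}.
\end{equation}
Both events are local, so \eqref{eq:formula} also holds for the free measure on $G$ or on any induced subgraph. The equality in \eqref{eq:glue} follows by applying \eqref{eq:formula} to both sides. The inequality is the FKG inequality for the decreasing events in \eqref{eq:formula}.

Under the conditioning in \eqref{eq:dominate}, the remaining edges have the law $\phi'_{p_c}$ of the free measure on $G\setminus\bigcup_iH_i$. Let $p=p_c-1/N$. The probability on the right of \eqref{eq:formula} is decreasing in $p$. So if $|H|\leq N$, and hence $e(H)\leq dN$, then
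\[
\phi'_{p_c}(H\text{ is a cluster})\leq\left(\frac{p_c(1-p)}{p(1-p_c)}\right)^{dN}\phi'_p(H\text{ is a cluster})\leq C\phi'_p(H\text{ is a cluster}).
\]
Sum over the subgraphs $H$ containing $x$ and $y$, and use $\phi'_p(x\lra y)\leq T_p(x,y)$.
\end{proof}

A single vertex has weight at least $(1-p_c)^d$. By \eqref{eq:glue}, a path with $n$ vertices therefore has weight at least $e^{-Cn}$.

\subsection{Bounding the number of bridges}\label{subsec:bridges}

The main step is a two-ghost inequality. Such inequalities are due to Hutchcroft \cite{HutLocal,HutPower,HutIsing} and go back to Aizenman, Kesten, and Newman \cite{AKN}. We give the proof of the version we need.

\begin{proof}[Proof of Proposition~\ref{prop:few}]
Write $p=p_c$ and define
\[
t_m=\sum_{v\sim o}\phi\bigl(K_o\neq K_v,\,|K_o|\geq m,\,|K_v|\geq m\bigr).
\]
In the definition of $\Br_N$, use the mass-transport principle to move the root to the near endpoint of the bridge being counted. Then close this bridge using the equality in \eqref{eq:glue}. We get
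\begin{equation}\label{eq:Br_tm}
\Br_N=\kappa\sum_{v\sim o}\phi\bigl[|K_o||K_v|\one(K_o\neq K_v,\,|K_o|+|K_v|\leq N)\bigr]\leq\kappa N\sum_{m=1}^Nt_m.
\end{equation}
It is therefore enough to show that $t_m=O(m^{-1/2-\alpha})$.

Colour each cluster red independently with probability $1/q$, and call an edge red if both its endpoints are red. Given the set of red vertices, the red edges are open independently with probability $p$. On a finite graph this observation of Bollob\'as, Grimmett, and Janson \cite{BGJ} holds because each red cluster carries weight $q\cdot q^{-1}=1$. It passes to the limit because, by \eqref{eq:finite}, the coloured finite-volume configurations converge weakly to the coloured configuration on $G$. Independently, mark each vertex with probability $1/m$. Write $\bP$ and $\bE$ for the resulting law and expectation.

Put $\xi_e=p$ if $e$ is red and closed, $\xi_e=-(1-p)$ if $e$ is red and open, and $\xi_e=0$ otherwise. Let $\xi(K)$ be the sum of $\xi_e$ over the edges touching $K$, which vanishes unless $K$ is red. Let $n_e$ be the number of clusters that touch $e$ and contain a mark. Applying the mass-transport principle to the positive and negative parts separately gives
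\begin{equation}\label{eq:AKN}
\frac12\sum_{e\ni o}\bE[\xi_en_e]=\bE\left[\frac{\xi(K)}{|K|}\one(K\text{ contains a mark})\right]\leq\bE\left[\frac{|\xi(K)|}{\max\{|K|,m\}}\right].
\end{equation}
Given the red set, the marks, and the states of the other red edges, $\xi_e$ has mean zero. Moreover, $n_e$ does not depend on the state of $e$ unless, with $e$ closed, its endpoints lie in distinct marked clusters. In that case closing $e$ raises $n_e$ by one. Hence
\[
\bE[\xi_en_e]=p\,\bP(e\text{ is red and its endpoints lie in distinct marked clusters}),
\]
and the left side of \eqref{eq:AKN} is at least $\frac12pq^{-2}(1-e^{-1})^2t_m$.

To bound the right side, condition on the red set and explore the red edges touching $K$ one at a time. The partial sums of the $\xi_e$ form a martingale with increments bounded by $1$. It stops after at most $d|K|$ steps, at the value $\xi(K)$. Evaluating it at time $d2^{j+1}$ gives
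\[
\bE\bigl[\xi(K)^2\one(|K|<2^{j+1})\bigr]\leq d\,\phi\bigl[\min\{|K|,2^{j+1}\}\bigr]\leq C2^{(1-\alpha)j}.
\]
By Cauchy--Schwarz, $\bE[|\xi(K)|\one(2^j\leq|K|<2^{j+1})]\leq C2^{(1/2-\alpha)j}$. Since $0\leq\alpha<1/2$, the right side of \eqref{eq:AKN} is at most
\[
C\sum_{j\geq0}\frac{2^{(1/2-\alpha)j}}{\max\{2^j,m\}}=O(m^{-1/2-\alpha}).\qedhere
\]
\end{proof}

\subsection{Cables}\label{subsec:cables}

A \textbf{random link} $X$ is specified by a law $\bP_x$ on links starting at $x$, for each $x\in V$, such that every automorphism $g$ carries $\bP_x$ to $\bP_{gx}$. The links may carry extra structure, such as the blocks introduced below. We associate to $X$ the kernels
\[
Q(x,y)=\bP_x(X\text{ ends at }y),\qquad W^+(x,z)=\bP_x(z\in X),\qquad W^-(z,y)=\sum_x\bP_x(z\in X,\ X\text{ ends at }y).
\]
By the mass-transport principle, $\mass(Q)=1$ and $\mass(W^+)=\mass(W^-)=\bE_o|X|$. Also $W^-(y,y)=1$.

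Given random links $X_1,X_2,\dots$, we \textbf{run them in sequence} by starting each one, independently, at the end of the previous one. They are allowed to overlap. The kernel $Q_1\cdots Q_{i-1}$ has column sums $1$, so for $i<j$,
\begin{equation}\label{eq:sequence}
\sum_x\bP_x(u\in X_i,\,v\in X_j)=W_i^-Q_{i+1}\cdots Q_{j-1}W_j^+(u,v).
\end{equation}
Taking $u=v=o$ and using the mass-transport principle once more,
\begin{equation}\label{eq:collision}
\bP_o(X_i\cap X_j\neq\emptyset)\leq\bE_o|X_i\cap X_j|=W_i^-Q_{i+1}\cdots Q_{j-1}W_j^+(o,o).
\end{equation}
We rule out collisions with a one-dimensional case of the Lov\'asz local lemma \cite{EL}.

\begin{lemma}\label{lem:LLL}
For $i<j$, let $E_{ij}$ be an automorphism-invariant event determined by $X_i,\dots,X_j$, with $\bP_o(E_{ij})\leq4^{-(j-i+1)}$. Let $A_n$ be the event that no $E_{ij}$ with $j\leq n$ occurs. Then $\bP_o(A_n)\geq2^{-n}$.
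\end{lemma}

\begin{proof}
By invariance, $E_{in}$ is independent of $X_1,\dots,X_{i-1}$. Suppose inductively that $\bP_o(A_j)\geq\frac12\bP_o(A_{j-1})$ for all $j<n$. Then
\[
\bP_o(A_{n-1})-\bP_o(A_n)\leq\sum_{i<n}\bP_o(A_{i-1})\bP_o(E_{in})\leq\bP_o(A_{n-1})\sum_{i<n}2^{n-i}4^{-(n-i+1)}\leq\tfrac12\bP_o(A_{n-1}).\qedhere
\]
\end{proof}

A \textbf{chain} of length $\ell$ is a link presented as a union of disjoint, nonempty, connected subgraphs $B_1,\dots,B_\ell$, called \textbf{blocks}, together with one edge from $B_s$ to $B_{s+1}$ for each $s<\ell$. It must start in $B_1$ and end in $B_\ell$. For a random chain we set
\[
D_{st}(u,v)=\sum_x\bP_x(u\in B_s,\,v\in B_t).
\]

\begin{defn}
Let $a\in\R$ and $b>0$. An \textbf{$(a,b)$-cable} consists of an integer $M$ and, for every sufficiently large $\ell$, a random chain of length $\ell$ whose blocks have at most $M$ vertices each, such that
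\begin{align}
\bP_x(\text{the underlying link is }L)&\leq e^{a\ell}\mu(L)&&\text{for every link $L$ starting at $x$,}\label{eq:cost}\\
\|D_{st}\|&\leq e^{-b(t-s)}&&\text{whenever }t-s\geq\ell/4.\label{eq:dispersion}
\end{align}
\end{defn}

\begin{lemma}\label{lem:exist}
An $(a,b)$-cable exists for some $a$ and $b$. Every $(a,b)$-cable has $a\geq0$.
\end{lemma}

\begin{proof}
Summing \eqref{eq:cost} over all links from $o$ with at most $M\ell$ vertices gives $1\leq e^{a\ell}\chi_{M\ell}\leq e^{a\ell}M\ell$. Letting $\ell\to\infty$ shows that $a\geq0$.

Since $G$ is nonamenable, the transition matrix of simple random walk has norm $\rho<1$ \cite[Chapter 6]{LP}. Let $X_1,X_2,\dots$ be traces of $m$-step simple random walks, run in sequence. Let $E_{i,i+1}$ be the event that $X_{i+1}$ contains the start of $X_i$, which has probability at most $(m+1)\rho^m$. For $j\geq i+2$, let $E_{ij}$ be the event that $X_i$ meets $X_j$. By \eqref{eq:collision} this has probability at most $(m+1)^2\rho^{m(j-i-1)}$. Fix $m$ so large that Lemma~\ref{lem:LLL} applies and $\rho^m\leq1/100$.

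Condition on $A_\ell$, and let $u_1$ be the start of $X_1$. For $i=1,\dots,\ell-1$ in turn, choose uniformly a simple path in $X_i$ that starts at $u_i$ and meets $X_{i+1}$ exactly in its last vertex. Call this last vertex $u_{i+1}$, and let $B_i$ be the rest of the path. The block $B_i$ is nonempty because $u_i\notin X_{i+1}$: for $i=1$ this is the failure of $E_{12}$, and for $i\geq2$ we have $u_i\in X_{i-1}$. Finally let $B_\ell=\{u_\ell\}$. We have $B_i\subseteq X_i$ for all $i$, and $B_i\cap X_{i+1}=\emptyset$ for $i<\ell$, so the blocks are disjoint and form a chain.

This chain is a path with at most $(m+1)\ell$ vertices. Its weight is at least $e^{-a\ell}$ for a constant $a$, which gives \eqref{eq:cost}. By \eqref{eq:sequence} and Lemma~\ref{lem:LLL},
\[
\|D_{st}\|\leq2^\ell(m+1)^2\rho^{m(t-s-1)}.
\]
If $t-s\geq\ell/4$ then $2^\ell\leq16^{t-s}$, so \eqref{eq:dispersion} holds with $b=1$ for large $\ell$.
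\end{proof}

\subsection{Splicing clusters into a cable}\label{subsec:splice}

Fix an $(a,b)$-cable with block size $M$. From now on constants may depend on this cable, but not on $N$. For large $N$ we set
\begin{equation}\label{eq:ell}
h=\lceil5b^{-1}\log N\rceil,\qquad\ell=3h,\qquad\text{so that}\qquad e^{-bh}\leq N^{-5}\quad\text{and}\quad M\ell\leq N.
\end{equation}
Let $Y$ be the random chain of length $\ell$ provided by the cable, with kernels $Q_Y$ and $W_Y^\pm$. Since $Q_Y\leq D_{1\ell}$, we have
\begin{equation}\label{eq:QY}
\|Q_Y\|\leq e^{-b(\ell-1)}\leq N^{-10}.
\end{equation}

The two ends of $Y$ will overlap the clusters that we wish to join, so we must cut them off. Choose $s\leq h$ and $t>2h$. The \textbf{core} is the link formed by the blocks $B_{s+1},\dots,B_{t-1}$ and the edges between them, from the vertex where the chain enters $B_{s+1}$ to the vertex where it leaves $B_{t-1}$. Optionally, prolong the core backwards by the edge from $B_s$ to $B_{s+1}$ and a simple path in $B_s$, possibly a single vertex. Optionally, prolong it forwards into $B_t$ in the same way. The start and end move to the tips of the added paths. Any link obtained like this, for some $s$ and $t$, is called a \textbf{trimming} of $Y$. For an arbitrary link $J$ we define
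\[
R(J)=\sum_x\bP_x(J\text{ is a trimming of }Y)\qquad\text{and}\qquad r(J)=R(J)/\mu(J).
\]

\begin{lemma}\label{lem:trim}
There is a constant $C_0\geq1$ such that $r(J)\leq r_*:=C_0\ell^2e^{a\ell}$ for every link $J$. Moreover, $r(J)=0$ if $|J|>M\ell$.
\end{lemma}

\begin{proof}
The second claim is clear. Given $J$, there are at most $(M+1)^2$ candidates $J^\circ$ for the core, since a core is obtained by removing a pendant path of at most $M$ vertices from each end. By \eqref{eq:glue}, each candidate satisfies $\mu(J^\circ)\leq C\mu(J)$.

A link $(H,x,y)$ underlying a chain with core $J^\circ$ consists of $J^\circ$ and two further connected subgraphs $H'\ni x$ and $H''\ni y$, each with at most $M\ell$ vertices. They are attached by single edges to the start and the end of $J^\circ$. There are at most $d^2$ choices for these two edges. For each choice, the events $\{H',J^\circ,H''\text{ are clusters}\}$ are disjoint as $(H',H'')$ varies. So by the equality in \eqref{eq:glue}, the total weight of all such links is at most $d^2\kappa^2(M\ell)^2\mu(J^\circ)$, where the factor $(M\ell)^2$ accounts for $x$ and $y$. Now apply \eqref{eq:cost}.
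\end{proof}

We measure how much of a link $L$ with $n$ bridges could be mistaken for a trimming by
\[
Z(L)=\sum_{1\leq i<j\leq n}r(L[i,j]),\qquad\text{and we put}\qquad\cZ_N(u,v)=\sum_{H\ni u,v:\ |H|\leq N}\mu(H)Z(H,u,v).
\]
The next lemma is the heart of the paper.

\begin{lemma}\label{lem:splice}
Let $\nu$ denote either $\mass$ or $\|\cdot\|$, and let $c>0$. If $N$ is sufficiently large and $\lambda:=\nu(S_N)\geq N^c$, then there exists an $(a',b')$-cable with
\[
e^{a'}=\frac{C\ell^4}{\lambda}\left(e^{a\ell}+\frac{\nu(\cZ_N)}{\lambda}\right)\qquad\text{and}\qquad b'=b(\ell-1)-6.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: The clusters to be inserted.} For a link $(H,x,y)$, let
\[
\bar Z(H,x,y)=\sum_{u,v\in H}W_Y^-(u,x)\,Z(H,u,v)\,W_Y^+(y,v).
\]
Let $z=1+2(M\ell)^2\nu(\cZ_N)/\lambda$. Call the link \emph{good} if $|H|\leq N$ and $\bar Z(H,x,y)\leq z$, and let $F(x,y)$ be the total weight of the good links from $x$ to $y$. Markov's inequality gives
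\[
S_N-F\leq z^{-1}(W_Y^-)^*\,\cZ_N\,(W_Y^+)^*.
\]
By \eqref{eq:kernels} it follows that $\nu(S_N-F)\leq(M\ell)^2\nu(\cZ_N)/z\leq\lambda/2$, and so $\mass(F)\geq\nu(F)\geq\lambda/2$. Let $P$ be the random link that takes each good value $L$ with probability $\mu(L)/\mass(F)$. Since $F\leq1$, we have
\begin{equation}\label{eq:P}
\bP_x(P=L)\leq2\mu(L)/\lambda\qquad\text{and}\qquad Q_P(x,y)\leq2/\lambda.
\end{equation}

\emph{Step 2: Avoiding collisions.} Run copies $P_1,Y_1,P_2,Y_2,\dots$ of $P$ and $Y$ in sequence, and also denote this sequence by $X_1,X_2,\dots$. Let $Y_0$ be the set consisting of the start of $P_1$. We regard the following events as bad.
\begin{enumerate}
\item[(i)] $X_i$ meets $X_j$, where $j\geq i+2$.
\item[(ii)] $P_i$ meets a block of $Y_i$ of index greater than $h$, or $P_{i+1}$ meets a block of $Y_i$ of index at most $2h$.
\item[(iii)] Writing $H_i$ for the graph of $P_i$, there are $u\in P_i\cap Y_{i-1}$ and $v\in P_i\cap Y_i$ with $Z(H_i,u,v)>100z$.
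\end{enumerate}

Consider (i), and suppose that $n\geq1$ copies of $Y$ lie strictly between $X_i$ and $X_j$. Then $n\geq(j-i)/4$, and \eqref{eq:collision} and \eqref{eq:QY} bound the probability by $N^{2-10n}\leq N^{-2(j-i)}$. In the only other case, $X_i$ and $X_j$ are consecutive copies of $Y$. Then \eqref{eq:collision} and \eqref{eq:P} give the bound $W_Y^-Q_PW_Y^+(o,o)\leq2(M\ell)^2/\lambda$, which tends to zero because $\lambda\geq N^c$.

Consider (ii). The chain $Y$ starts in its first block and ends in its last. As in \eqref{eq:collision}, the probability that $P_i$ meets block $s$ of $Y_i$ is therefore at most $W_P^-D_{1s}(o,o)$, and the probability that $P_{i+1}$ meets block $t$ is at most $D_{t\ell}W_P^+(o,o)$. For $s>h$ and $t\leq2h$, both are at most $Ne^{-bh}$ by \eqref{eq:dispersion}. So each of the two events in (ii) has probability at most $\ell N^{-4}$.

Consider (iii). For $i\geq2$, use the mass-transport principle to move the root from the start of $Y_{i-1}$ to the start of $P_i$. This gives
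\[
\bE_o\sum_{u\in P_i\cap Y_{i-1}}\ \sum_{v\in P_i\cap Y_i}Z(H_i,u,v)=\bE_o\bar Z(P)\leq z.
\]
For $i=1$ the same upper bound holds because $W_Y^-(o,o)=1$. So (iii) has probability at most $1/100$.

Each event in (ii) involves two consecutive links, and each event in (iii) involves at most three. Since $1/100<4^{-3}$, Lemma~\ref{lem:LLL} applies once $N$ is large. Thus, for each $k$, the event $A$ that no bad event occurs among $P_1,Y_1,\dots,P_k,Y_k$ has probability at least $4^{-k}$.

\emph{Step 3: The new chain.} Condition on $A$. For each $i<k$, let $B_s$ be the last block of $Y_i$ that meets $P_i$, and let $B_t$ be the first that meets $P_{i+1}$. These exist, and $s\leq h$ and $t>2h$. Starting from the vertex where $Y_i$ leaves $B_s$, follow a simple path in $B_s$ until it first hits $P_i$. Starting from the vertex where $Y_i$ enters $B_t$, follow a simple path in $B_t$ until it first hits $P_{i+1}$. Choose both paths uniformly at random, so as to preserve invariance.

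Prolong the core by these two paths, omitting the final vertex of each. This gives a trimming $J_i$ of $Y_i$ that is disjoint from $P_i$ and $P_{i+1}$. An edge of $Y_i$ joins the start of $J_i$ to a vertex of $P_i\cap Y_i$, and another joins its end to a vertex of $P_{i+1}\cap Y_i$. We call these two edges \emph{joints}.

Since no event of type (i) occurs, the links $P_1,J_1,P_2,\dots,J_{k-1},P_k$ are pairwise disjoint. Together with the $2(k-1)$ joints they form a link $Y'$ from the start of $P_1$ to the end of $P_k$. We make $Y'$ a chain of length $k$. For $i<k$ its $i$th block consists of $P_i$, $J_i$, and the joint between them, and its last block is $P_k$. Every block has at most $2N$ vertices. It remains to check \eqref{eq:cost} and \eqref{eq:dispersion} for large $k$.

\emph{Step 4: Dispersion.} The $i$th block of $Y'$ lies in $P_i\cup Y_i$. By \eqref{eq:sequence}, \eqref{eq:QY}, and the bound $\bP_x(A)\geq4^{-k}$, the kernels $D'_{st}$ of $Y'$ satisfy
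\[
\|D'_{st}\|\leq4^k\cdot4N^2e^{-b(\ell-1)(t-s-1)}.
\]
If $t-s\geq k/4$ then $4^k\leq256^{t-s}$. Since $256<e^6$, the right side is then at most $e^{-b'(t-s)}$ for all sufficiently large $k$.

\emph{Step 5: Cost.} Fix a link $L$ from $x$ to $y$, with $n$ bridges. If $Y'=L$, then the joints are among the bridges of $L$. Their positions form a sequence
\[
0=i_0<j_1<i_1<j_2<\dots<i_{k-1}<j_k=n+1
\]
such that $P_t$ has the same graph as $L[i_{t-1},j_t]$ and $J_t=L[j_t,i_t]$. The link $L[i_{t-1},j_t]$ starts in $P_t\cap Y_{t-1}$ and ends in $P_t\cap Y_t$. Since no event of type (iii) occurs,
\begin{equation}\label{eq:admissible}
Z(L[i_{t-1},j_t])\leq100z\qquad\text{for all }t\leq k.
\end{equation}
Call a sequence of positions \emph{admissible} if it satisfies \eqref{eq:admissible}.

Fix an admissible sequence, and let us bound its probability before conditioning on $A$. Wherever $P_t$ starts, \eqref{eq:P} shows that it has the prescribed graph and a given end with probability at most $2\mu(L[i_{t-1},j_t])/\lambda$. For $t<k$ we sum, over this end, the probability that the copy of $Y$ started there has $L[j_t,i_t]$ as a trimming. This contributes a factor of at most $R(L[j_t,i_t])$. The end of $P_k$ must be $y$. The probability is therefore at most
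\[
\Bigl(\frac2\lambda\Bigr)^k\prod_{t=1}^k\mu(L[i_{t-1},j_t])\prod_{t=1}^{k-1}R(L[j_t,i_t])\leq\Bigl(\frac2\lambda\Bigr)^k\kappa^{-2(k-1)}\mu(L)\prod_{t=1}^{k-1}r(L[j_t,i_t]),
\]
where we used the inequality in \eqref{eq:glue}.

We claim that for every $i$,
\begin{equation}\label{eq:onestep}
\sum_{i<j<i'\leq n}\one\bigl(Z(L[i,j])\leq100z\bigr)\,r(L[j,i'])\leq\Xi:=100z+(M\ell+1)^2r_*.
\end{equation}
Let $j_*$ be the largest $j$ for which the indicator is nonzero; if there is none, the sum vanishes. The terms with $i'<j_*$ add up to at most $Z(L[i,j_*])\leq100z$. Every other nonzero term has $j\leq j_*\leq i'$ and $i'-j\leq M\ell$. There are at most $(M\ell+1)^2$ such terms, each at most $r_*$ by Lemma~\ref{lem:trim}. This proves \eqref{eq:onestep}.

Now sum over admissible sequences, applying \eqref{eq:onestep} to the pairs $(j_t,i_t)$ for $t=k-1,\dots,1$ in turn. Dividing by $\bP_x(A)$ and using $\Xi\geq1$, we obtain
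\[
\bP_x(Y'=L\mid A)\leq\left(\frac{8\max\{1,\kappa^{-2}\}\,\Xi}{\lambda}\right)^k\mu(L).
\]
Since $a\geq0$, we have $\Xi\leq C\ell^4(e^{a\ell}+\nu(\cZ_N)/\lambda)$. This is \eqref{eq:cost} with the stated value of $a'$.
\end{proof}

\subsection{Iterating the construction}\label{subsec:iterate}

In the next lemma it is essential that $c$ does not depend on the cable. The values of $N$ may depend on it.

\begin{lemma}\label{lem:iterate}
Let $\nu$ denote either $\mass$ or $\|\cdot\|$, and let $c>0$. Then it is not possible that, for every cable, there are infinitely many $N$ such that
\begin{equation}\label{eq:gain}
\nu(S_N)\geq N^c\qquad\text{and}\qquad\nu(\cZ_N)\leq N^{-c}e^{a\ell}\nu(S_N)^2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose otherwise, and take any $(a,b)$-cable. For large $N$ satisfying \eqref{eq:gain}, Lemma~\ref{lem:splice} gives an $(a',b')$-cable with
\[
a'\leq a\ell-c\log N+O(\log\log N)\qquad\text{and}\qquad b'=b\ell-O(1).
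\]
By \eqref{eq:ell} we have $b\ell=15\log N+O(1)$. Taking $N$ large enough, we get $a'/b'\leq a/b-c/16$. Start from the cable of Lemma~\ref{lem:exist} and repeat this step. After finitely many steps we reach a cable with $a<0$, contradicting the same lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:many}]
If the claim fails, there is $c>0$ such that $\chi_N^2\geq N^{2c}(\chi_N+\Br_N)$ for infinitely many $N$. For these $N$ we have $\chi_N\geq N^{2c}$. Take any cable. By Lemma~\ref{lem:trim}, every link satisfies $Z(L)\leq M\ell\,r_*\Br(L)$. Hence
\[
\mass(\cZ_N)\leq M\ell\,r_*\Br_N\leq C\ell^3e^{a\ell}N^{-2c}\chi_N^2.
\]
So \eqref{eq:gain} holds with $\nu=\mass$ for infinitely many $N$, contradicting Lemma~\ref{lem:iterate}.
\end{proof}

The proof of Theorem~\ref{thm:tail} is now complete, and we may use it.

\begin{proof}[Proof of Proposition~\ref{prop:norm}]
If the claim fails, there is $c>0$ such that $\|S_N\|\geq N^c$ for infinitely many $N$. We will show that, for every cable, $\|\cZ_N\|\leq1$ for all large $N$. Since $a\geq0$, this gives \eqref{eq:gain} with $\nu=\|\cdot\|$ for infinitely many $N$, contradicting Lemma~\ref{lem:iterate}.

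Let $\bar R(x,y)$ be the sum of $R(J)$ over all links $J$ from $x$ to $y$. A trimming starts in a block of index at most $h+1$ and ends in a block of index at least $2h$. For a given chain, the number of trimmings with a given start and end is bounded in terms of $M$. Since $h-1\geq\ell/4$ for large $N$, we deduce from \eqref{eq:dispersion} that
\[
\|\bar R\|\leq C\sum_{s\leq h+1}\ \sum_{t\geq2h}\|D_{st}\|\leq C\ell^2N^{-5}.
\]

Each term of $\cZ_N(u,v)$ corresponds to a subgraph made of a link $J$ and two subgraphs $H'\ni u$ and $H''\ni v$, each of size at most $N$, attached by single edges to the start and the end of $J$. By \eqref{eq:glue}, this term equals
\[
\kappa^2R(J)\,\phi(H'\text{ and }H''\text{ are clusters}\mid J\text{ is a cluster}).
\]
Fix $J$ and the two edges. Sum first over $H''$ and then over $H'$, using \eqref{eq:dominate} each time. Writing $I_G$ for the adjacency matrix of $G$, we obtain
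\[
\cZ_N\leq C\,T_{p_c-1/N}\,I_G\,\bar R\,I_G\,T_{p_c-1/N}.
\]
Theorem~\ref{thm:tail} and \eqref{eq:OSSS} with $\delta=3$ give $\|T_{p_c-1/N}\|\leq\phi_{p_c-1/N}[|K|]\leq CN^2$. Therefore $\|\cZ_N\|\leq C\ell^2N^{-1}$, which tends to zero.
\end{proof}

\section{Proof of the corollary}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:near}]
The moment bound is \eqref{eq:OSSS} with $\delta=2+\eps$, which applies by Theorem~\ref{thm:tail}.

For the norm bound, let $p<p_c$ and $N=\lceil(p_c-p)^{-10}\rceil$. Couple configurations $\omega\sim\phi_p$ and $\omega'\sim\phi_{p_c}$ so that $\omega\subseteq\omega'$, and let
\[
U(x,y)=\bP\bigl(x\lra y\text{ in }\omega,\ |K_x(\omega')|>N\bigr).
\]
Then $U$ is symmetric and $T_p\leq S_N+U$. By Cauchy--Schwarz, Theorem~\ref{thm:tail}, and \eqref{eq:OSSS} with $\delta=5/2$, every row sum of $U$ is at most
\[
\phi_p\bigl[|K|^2\bigr]^{1/2}\phi_{p_c}(|K|>N)^{1/2}\leq C(p_c-p)^{-2}N^{-1/5}\leq C.
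\]
Schur's test gives $\|T_p\|\leq\|S_N\|+C$, and Proposition~\ref{prop:norm} finishes the proof.
\end{proof}

\section{Closing remarks and questions}\label{sec:closing}

\subsection{An example with large cluster weight}\label{subsec:example}

Let $G$ be the standard Cayley graph of the free product $\Z^2*(\Z/2\Z)$. It is a tree of copies of $\Z^2$ joined by cut edges. Under $\phi_p$, these copies carry independent free random-cluster configurations, and the cut edges are open independently with probability $p/(p+q(1-p))$.

The critical point of $\Z^2$ is $p_0=\sqrt q/(1+\sqrt q)$ \cite{BDC}. At $p_0$, the free correlation length on $\Z^2$ is finite for $q>4$ and tends to zero as $q\to\infty$ \cite{DGHMT}. By supermultiplicativity of the two-point function, the mean cluster size within a copy therefore stays bounded as $q\to\infty$. Meanwhile a cut edge is open with probability $1/(1+\sqrt q)$. So for large $q$, the copies visited by $K$ form a subcritical branching process, and $\phi_{p_0}[|K|]<\infty$.

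For $p>p_0$, each copy contains a unique infinite cluster. By the FKG inequality, $T_p$ is then bounded below on $\Z^2\times\Z^2$. Thus $p_c=p_0$, the mean cluster size is finite at $p_c$, and $\|T_p\|=\infty$ for all $p>p_c$. In particular, the inequality $\delta\leq2$ can be strict, and Theorem~\ref{thm:triangle} need not extend beyond $p_c$.

\subsection{Sharper bounds}

Our argument needs a gain of a power of $N$ at each step, so it cannot detect subpolynomial corrections. The following question has a positive answer for $q=1$ \cite{OpenAI}.

\begin{question}
Under the hypotheses of Theorem~\ref{thm:triangle}, is $\|T_{p_c}\|$ finite for every $q\geq1$? Is $\phi_{p_c}(|K|\geq n)=O(n^{-1/2})$?
\end{question}

\subsection{Wired boundary conditions}

Our results concern the free measure. For $q>2$, the wired model on a nonamenable transitive graph is expected to have a discontinuous phase transition; see \cite{HutIsing}. We do not prove this. On a regular tree, the wired critical point is then strictly smaller than the free one, and it is natural to ask whether this is a general fact.

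\begin{question}
Under the hypotheses of Theorem~\ref{thm:triangle}, is the wired critical point strictly smaller than $p_c$ for every $q>2$?
\end{question}

\end{document}
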